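# Multiplication by $h_1$ down to slope 1/5, and Mahowald's conjecture on the Moore spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guillou and Isaksen proved that $h_1$ acts bijectively on the cohomology of the $\mathbb C$-motivic Steenrod algebra above a line of slope 1/2. We enlarge this region by a sharp plane involving the weight. We then show that $h_1^4$ kills all $h_1$-power torsion when $f\ge \frac15s+\frac35\log_2s+2$. The exponent and both coefficients are optimal. Above a translate of this curve we locate the bases of the $h_1$-towers to within one step. We also compute the $v_1$-periodic Ext of the mod 2 Moore spectrum, which proves a conjecture of Mahowald from 1970.

## 1. Introduction

Let $\mathrm{Ext}^{s,f,w}$ be the cohomology of the mod 2 $\mathbb C$-motivic Steenrod algebra in stem $s$, filtration $f$ and weight $w$. Let $M$ be the homology of the mod 2 Moore spectrum.

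### Previous results

* Guillou and Isaksen [GI1] proved that, for $s>0$, multiplication by $h_1$ on $\mathrm{Ext}^{s,f,w}$ is bijective if $f\ge s/2+2$ and surjective if $f\ge s/2+1/2$. They computed $h_1^{-1}\mathrm{Ext}$ in [GI2].
* Andrews and Miller [AM, §4] proved a theorem which says, in our grading, that $h_1$-localization is an isomorphism for the cofiber of $\tau$ when $5w-3s>5$.
* Li [Li] studied $v_1$-periodicity of the $h_1$-torsion above slope 1/5, following Krause [Kr], and raised the problem of finding the bases of the $h_1$-towers. Particular towers are treated in [Th] and [IKLRZ].
* Mahowald [Ma] conjectured a formula for the classical groups $v_1^{-1}\mathrm{Ext}_{cl}(M)$. Palmieri [Pal] set up a spectral sequence for them. Panchev [Pan] reduced the conjecture to two statements that he left open: a formula for the first differential, and the absence of later ones. The analogous groups for $M\wedge C\eta$ were computed in [DM]. The Adams $E_\infty$-page of the Moore spectrum above slope 1/5 was determined in [Ch].

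### New results

**Theorem 1.** *Let $s>0$. The map $h_1:\mathrm{Ext}^{s,f,w}\to\mathrm{Ext}^{s+1,f+1,w+1}$ is*

* *bijective if $f\ge\min(\tfrac s2+2,\ 2s-3w+4)$;*
* *surjective if $f\ge\min(\tfrac s2+\tfrac12,\ 2s-3w+1)$.*

*The constants 4 and 1 are optimal. Every point of the cone $s/5\le f\le\min(s/2,\,2s-3w)$ lies within bounded distance of a degree where $h_1$ is not bijective.*

The first entry of each minimum is [GI1]. Since $f-2s+3w=(5w-3s)+(s+f-2w)$, the second entry gains the Chow degree $s+f-2w\ge0$ over the Andrews–Miller plane.

For $\kappa\in\mathbb R$ put
$$\Omega_\kappa=\{(s,f): s\ge1,\ f\ge \tfrac15s+\tfrac35\log_2 s+\kappa\}.$$

**Theorem 2.**

(a) *In $\Omega_2$, every $h_1$-power torsion class of $\mathrm{Ext}$ is killed by $h_1^4$.*

(b) *There is no $\Omega_\kappa$ in which $h_1^3$ suffices.*

(c) *For every $N$ there is $\kappa\in\mathbb R$ such that $\Omega_\kappa$ contains, in arbitrarily large stems, $h_1$-power torsion classes not killed by $h_1^N$.*

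So neither $1/5$ nor $3/5$ can be lowered, even if the exponent 4 is raised.

Let $\Pi=\mathbb F_2[x_1,x_2,\dots]$ with $|x_n|=(2^{n+2}-1,2,2^{n+1})$. Let $\delta$ be the derivation with $\delta x_1=0$ and $\delta x_n=x_1x_{n-1}^2$ for $n\ge2$. Put $\mathcal B=\operatorname{im}\delta$ and $\mathcal H=\ker\delta/\mathcal B$. Let $q_n$, often written $v_n$, have degree $(2^{n+1}-2,1,2^n-1)$. Let $v$ be the $v_1^4$-self-map of $M$ (Lemma 6.1).

**Theorem 3.** *As a module over $\mathbb F_2[\tau,h_1,v^{\pm1}]$, the localization $v^{-1}\mathrm{Ext}(M)$ is isomorphic to*
$$\mathbb F_2[v^{\pm1}]\otimes\left(\mathcal H\{1,q_1\}\otimes\frac{\mathbb F_2[\tau,h_1]}{(\tau h_1^3)}\ \oplus\ \mathcal B\{1,q_1,q_1^2,q_1^3\}\otimes\frac{\mathbb F_2[\tau,h_1]}{(\tau h_1)}\right).$$

Setting $\tau=1$ gives one periodic $bo\wedge M$ pattern for each basis element of $\mathcal H$, and one periodic $bu\wedge M$ pattern for each basis element of $\mathcal B$. This is **Mahowald's conjecture**, as stated in [Pan, §5].

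To describe the towers, put $u_n=q_{n+1}/q_1$. Define $\bar u_n$ by Milnor's conjugation formula:
$$\Big(\sum_{n\ge0}u_nF^n\Big)^{-1}=\sum_{n\ge0}\bar u_nF^n,\qquad\text{where } Fa=a^2F.$$
Each nonzero homogeneous element of $h_1^{-1}\mathrm{Ext}=\mathbb F_2[h_1^{\pm1},q_1^4,q_2,q_3,\dots]$ is uniquely $h_1^kq_1^c\varphi$ with $\varphi\in\mathbb F_2[u_1,u_2,\dots]$. Let $\lambda(\varphi)$ be the ordinary degree of $\varphi$ as a polynomial in $\bar u_1,\bar u_2,\dots$.

**Theorem 4.** *There is a constant $\kappa$ such that the following hold in $\Omega_\kappa$.*

(a) *The map $\mathrm{Ext}(M)\to v^{-1}\mathrm{Ext}(M)$ is bijective on $h_1$-power torsion.*

(b) *A class of $\mathrm{Ext}$ killed by a power of $\tau$ and by a power of $h_1$ is killed by $h_1$.*

(c) *A class $h_1^kq_1^c\varphi\in h_1^{-1}\mathrm{Ext}$ comes from $\mathrm{Ext}$ if $k>\lambda(\varphi)$, and does not if $k<\lambda(\varphi)$.*

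We do not make this $\kappa$ explicit, and we do not decide the case $k=\lambda(\varphi)$.

## 2. Conventions and standard facts

Write $h=h_1$ and
$$\ell=5f-s,\qquad e=2s-f-3w.$$
The dual Steenrod algebra is $A=\mathbb F_2[\tau][\tau_0,\tau_1,\dots,\xi_1,\xi_2,\dots]/(\tau_i^2+\tau\xi_{i+1})$, with
$$\Delta\xi_n=\sum\xi_{n-i}^{2^i}\otimes\xi_i,\qquad \Delta\tau_n=\tau_n\otimes1+\sum\xi_{n-i}^{2^i}\otimes\tau_i .$$
We write $\mathrm{Ext}_\Gamma(X)$ for the cobar cohomology of a left $\Gamma$-comodule $X$, and omit $\Gamma$ when it is $A$. The unit comodule is $S$. For finite $X$, each $\mathrm{Ext}^{s,f,*}(X)$ is finitely generated over $\mathbb F_2[\tau]$. Setting $\tau=1$ gives the classical groups $\mathrm{Ext}_{cl}$, also indexed by stem and filtration.

Let $M=\langle1,\tau_0\rangle$ and $C=\langle1,\xi_1\rangle$ be the cofibers of $h_0$ and $h$, and let $Y=M\otimes C$. There are long exact sequences
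$$\mathrm{Ext}^{s+2,f,w+1}(C\otimes X)\xrightarrow{p}\mathrm{Ext}^{s,f,w}(X)\xrightarrow{h}\mathrm{Ext}^{s+1,f+1,w+1}(X)\xrightarrow{i}\mathrm{Ext}^{s+1,f+1,w+1}(C\otimes X),\tag{1}$$
and similar ones for $h_0$ and $\tau$. Let $\beta:M\to M$ send $\tau_0\mapsto1\mapsto0$.

We use the following known facts.

**(F1)** We have $h_0h=0$ and $\tau h^3=h_0^2h_2$ [DI]. Since $h_0^2$ kills $\mathrm{Ext}(M)$, so does $\tau h^3$.

**(F2)** Both $\mathrm{Ext}$ and $\mathrm{Ext}_{cl}$ vanish for $f>s>0$. Also $\mathrm{Ext}^{\sigma,k}_{cl}(M)=0$ for $\sigma<2k-2$. See [A] and [GI1].

**(F3)** Put $A'=A/(\tau,\tau_0)$. By change of rings, $\mathrm{Ext}(M\otimes X/\tau)=\mathrm{Ext}_{A'}(X/\tau)$. Let $B=\mathbb F_2[\xi_1,\xi_2,\dots]$ coact on $Q=\mathbb F_2[q_1,q_2,\dots]$ by $q_n\mapsto\sum_{i\ge1}\xi_{n-i}^{2^i}\otimes q_i$. The Cartan–Eilenberg spectral sequence for $B\subset A'$ collapses, because $A'$ is graded by the number of $\tau_i$'s. Thus
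$$H:=\mathrm{Ext}(M/\tau)=\mathrm{Ext}_B(Q),\qquad \mathrm{Ext}(Y/\tau)=\mathrm{Ext}_B(C\otimes Q),$$
and $H$ is a commutative ring. The summand $Q^c$ of polynomial degree $c$ contributes in Chow degree $c$.

The Hopf algebra $B$ is the classical dual Steenrod algebra with degrees doubled. Classical degree $(\sigma,k)$ becomes $(2\sigma+k,k,\sigma+k)$, where $e=\sigma-2k$ and $\ell=-2e$. So (F2) gives
$$\mathrm{Ext}_B(C)\text{ is concentrated in degrees with }e\ge-2\text{ and }\ell\le4.\tag{2}$$

**(F4)** For a bounded below $B$-comodule, restriction to the exterior quotient $\Lambda(\xi_1)$ is an isomorphism on Ext after inverting $h$ [AM, §4]. Applying this to each $Q^c$ gives
$$L:=h^{-1}H=\mathbb F_2[h^{\pm1},q_1,q_2,\dots].$$

## 3. Proof of Theorem 1

We first recall why $\mathrm{Ext}_{cl}^{\sigma,k}(Y\otimes X)=0$ for $\sigma<2k$, whenever $X$ is concentrated in nonnegative degrees. Embed $Y\otimes X$ in its tensor product with $A_{cl}\square_{A(1)}\mathbb F_2$, where $A(1)$ denotes the usual quotient Hopf algebra. Since $Y=A(1)\square_{\Lambda(\tau_1)}\mathbb F_2$, the Ext of this tensor product is $\mathrm{Ext}_{\Lambda(\tau_1)}(X)$, which lies in $\sigma\ge2k$. The cokernel is $Y\otimes X'$ with $X'$ in degrees at least 4. Induction on $k$ proves the claim.

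For $c\ge1$, the subcomodule $C\otimes\langle q_1^c,q_1^{c-1}q_2\rangle$ of $C\otimes Q^c$ is the double of the classical $Y$, multiplied by $q_1^c$. Since $e(q_n)=2^n-2$, its Ext lies in $e\ge0$. All other monomials of $Q^c$ have $e\ge4$. By (2), $\mathrm{Ext}_B(C\otimes Q^c)$ lies in $e\ge0$. As $e(\tau)=3$, filtering by powers of $\tau$ gives:
$$\mathrm{Ext}(Y)\text{ vanishes in degrees with }e<0\text{ and positive Chow degree.}$$

Let $x\ne0$ be an $h_0$-power torsion class of $\mathrm{Ext}(C)$. Let $x'$ be its last nonzero $h_0$-power multiple, of degree $(s,f,w)$. Then $x'$ comes from $\mathrm{Ext}^{s+1,f,w}(Y)$. This degree has positive Chow degree, so $e(x')+2\ge0$. Since $e(h_0)=-1$, we get $e(x)\ge-2$.

Now use (1) with $X=S$ and $s>0$. By (F2), the first group and the image of $i$ are $h_0$-power torsion. Their $e$-degrees are $e+1$ and $e-2$. So $h$ is injective if $e\le-4$ and surjective if $e\le-1$. Together with [GI1], this gives the stated ranges.

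The nonzero class $h_1^2h_3\in\mathrm{Ext}^{9,3,6}$ is killed by $h_1$, and $h_0h_2\in\mathrm{Ext}^{3,2,2}$ is not divisible by $h_1$ [DI]. So both constants are optimal. The assertion about the cone is proved after Lemma 7.1. ∎

## 4. Inverting $q_1$ modulo $\tau$

Put $R=q_1^{-1}H$. Let $\Gamma=\Lambda(\tau_1,\xi_1,\xi_2,\dots)$ be the quotient of $A'$ by all $\xi_n^2$ and by the $\tau_n$ with $n\ge2$. The computation of $R$ follows Miller's method [Mi]; see also [Pal]. What we need in addition is the embedding in (b).

**Lemma 4.1.**

(a) *For finite $X$, restriction $q_1^{-1}\mathrm{Ext}_{A'}(X)\to q_1^{-1}\mathrm{Ext}_\Gamma(X)$ is an isomorphism. In particular $R=\mathbb F_2[q_1^{\pm1},y_1,y_2,\dots]$, where $y_n$ restricts to $[\xi_n]$, $y_1=h$, and $|y_n|=(2^{n+1}-3,1,2^n-1)$.*

(b) *The map $R\to q_1^{-1}L$ sends $y_{n+1}$ to $h\bar u_n$. It is injective.*

*Proof.* We have $q_1^{-1}Q=\mathbb F_2[q_1^{\pm1}]\otimes\mathbb F_2[u_1,u_2,\dots]$. The map $u_n\mapsto\xi_n^2$ identifies the second factor with the comodule algebra $B\square_{\Lambda(\xi_1,\xi_2,\dots)}\mathbb F_2$. Change of rings gives (a) for $X=\mathbb F_2$, and the five lemma gives it in general.

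Under this identification, the cochain
$$\sum_{i=1}^n\bar\xi_i\otimes\bar u_{n-i}^{2^{i-1}}$$
becomes $\Delta\bar\xi_n+1\otimes\bar\xi_n$, so it is a cocycle. Over $\Gamma$ it restricts to $[\xi_n]$, so it represents $y_n$. Over $\Lambda(\xi_1)$ it restricts to $[\xi_1]\otimes\bar u_{n-1}$. The images of the generators are algebraically independent, which proves (b). ∎

We regard both $R$ and $L$ as subrings of $q_1^{-1}L$. Note that $\ell(h)=4$, $\ell(q_1)=3$ and $\ell(y_n)=8-2^{n+1}$.

**Lemma 4.2.** *For $\ell\ge8$, multiplication by $q_1$ on $\mathrm{Ext}(Y/\tau)$ is bijective, and $\mathrm{Ext}(Y/\tau)\cong R/h$.*

*Proof.* We have $\ell(q_n)<0$ for $n\ge2$. By (2), $\mathrm{Ext}_B(C\otimes Q/q_1)$ vanishes for $\ell>4$. The kernel and cokernel of $q_1$ on degree $(s,f)$ are controlled by this group in degrees $(s+3,f)$ and $(s+2,f+1)$. Both vanish if $\ell\ge8$. Finally $q_1^{-1}\mathrm{Ext}(Y/\tau)=R/h$ by (1), since $h$ is injective on $R$. ∎

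**Lemma 4.3.** *Every homogeneous $a\in R\cap L$ with $\ell(a)\ge4$ comes from $H$.*

*Proof.* Since $a\in L$, some $h^Na$ is the image of a class $b\in H$. If $N\ge1$, then $\ell(b)\ge8$ and $b$ maps to zero in $R/h$. By Lemma 4.2 and (1), $b=hb'$. Then $b'$ maps to $h^{N-1}a$. Repeat until $N=0$. ∎

## 5. Proof of Theorem 2

**Proposition 5.1.** *If $(s,f)\in\Omega_2$, then $H\to R/h$ is onto in degree $(s+2,f)$, and $H^{s,f}$ has no $h$-power torsion.*

*Proof.* The polynomial $\bar u_n$ is $u_1^{2^n-1}$ plus monomials in the $u_i$ with at most $2^n-3$ factors. The same holds with $u$ and $\bar u$ exchanged. So the following elements lie in $R\cap L$.

| element | image in $R/h$ |
|---|---|
| $q_1h^{2^n-1}u_n$ | $q_1y_2^{2^n-1}$ |
| $q_1^{2^{n-1}-1}h\bar u_{n-1}$ | $q_1^{2^{n-1}-1}y_n$ |
| $q_1^{13}h^5(\bar u_2^5+\bar u_4)$ | $q_1^{13}y_3^5$ |

In the last row the two terms $u_1^{15}$ cancel.

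Let $\mu(k)$ be the least number of terms of the form $2^n-1$ with sum $k$. For $k\ge1$ we have $\mu(k)\le\log_2(2k)$. Indeed, put $j=\lfloor\log_2k\rfloor+1$. Then $j\le k+j<2^{j+1}-1$, so $k+j$ has at most $j$ binary ones and is a sum of exactly $j$ powers of 2.

Let $m=q_1^cy_2^{k_2}y_3^{k_3}\cdots$ have degree $(s+2,f)$. Then
$$\ell(m)=3c-\sum_{n\ge3}(2^{n+1}-8)k_n\ \ge\ 3\log_2s+8.$$
In particular $c>0$. Hence $k_2\le(s+2)/5$ and $\mu(k_2)\le\log_2s$.

Write $k_3=5a+r$ with $0\le r\le4$. Multiplying entries of the table and a power of $q_1$, we see that $m$ lifts to $R\cap L$ provided that
$$c\ge c':=\mu(k_2)+13a+3r+\sum_{n\ge4}(2^{n-1}-1)k_n .$$
Now $39a+9r\le8k_3+4$, and $3(2^{n-1}-1)\le2^{n+1}-8$ for $n\ge4$. Therefore
$$3c'\le3\mu(k_2)+4+3c-\ell(m)\le3c.$$
By Lemma 4.3, $m$ lifts to $H$.

By Lemma 4.2 and (1), $h$ is then injective on $H^{s,f}$. Since $\Omega_2$ is closed under adding $(1,1)$, so is every power of $h$. ∎

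**Proof of (a).** Let $x$ be an $h$-power torsion class in $\Omega_2$. Its image in $H$ is zero, so its image in $\mathrm{Ext}(M)$ is divisible by $\tau$. By (F1), $h^3x$ maps to zero in $\mathrm{Ext}(M)$. So $h^3x$ is divisible by $h_0$, and $h^4x=0$. ∎

**Proof of (b).** Classically $h_1^3Pd_0\ne0$ [Ta]. The classical Adams–May periodicity theorem ([A], [Kr, Theorem 5.14]) says that $\langle h_4,h_0^8,-\rangle$ is an isomorphism in positive stems when $f>s/2-5$ and $f>s/5+12/5$. It gives classes $z_k$ in degrees $(22+16k,8+8k)$ with $h_1^3z_k\ne0$. Choose motivic lifts $\tilde z_k$. Then $\tau\tilde z_k$ is killed by $h^4$ but not by $h^3$. These classes eventually lie in any $\Omega_\kappa$. ∎

**Proof of (c).** The arithmetic obstruction used here is of the kind found by Thai [Th].

Take $n$ large, and put $c=n-1$ and $d=2^n-n$. By Lemma 4.2, $m=q_1^cy_2^d$ is a class in $\mathrm{Ext}(Y/\tau)$. A lift of $m$ to $H$ would have nonzero image in $R\cap L$. A monomial of $L$ in this degree has the form $h^dq_{i_1}\cdots q_{i_c}$ with
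$$\sum_j2^{i_j-1}=d+c=2^n-1.$$
This is impossible with only $n-1$ summands. Thus $p(m)\in H$ is nonzero and killed by $h$. It has $\ell=3n-1$ and stem $s\le5\cdot2^n$, so $\ell\ge3\log_2s-8$.

An $h$-power torsion class of $H$ with $\ell\ge8$ maps to zero in $R$. It is therefore divisible by $h$, by Lemma 4.2 and (1). So for $n$ large relative to $N$, we can write $p(m)=h^{4N}a$. The class $a$ is $h$-power torsion and is not killed by $h^{4N}$.

We now transfer this to the sphere. Let $\gamma$ be $\tau$ or $h_0$, so that $h^4\gamma=0$. Suppose $a\in\mathrm{Ext}(X/\gamma)$ is $h$-power torsion and $h^{2j}a\ne0$. We claim that $\mathrm{Ext}(X)$ has an $h$-power torsion class not killed by $h^j$, in a degree at distance $O(j)$ from $a$.

If the boundary of $a$ is not killed by $h^j$, use it. Otherwise $h^ja$ lifts to some $b\in\mathrm{Ext}(X)$, and $h^jb\ne0$. Some $h$-power multiple of $b$ is divisible by $\gamma$, so $b$ is $h$-power torsion. This proves the claim.

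Apply the claim to $(X,\gamma)=(M,\tau)$ and then to $(S,h_0)$. The total change of degree is bounded in terms of $N$ alone, which proves (c). ∎

**Remark.** The main theorem of [Li] is stated as a periodicity isomorphism on the $h_1$-torsion for $f>s/5+12/5$. Its proof works with the fiber of $h_1$-localization, which also sees the cokernel of the localization map. Theorem 2 shows that injectivity cannot hold on the torsion subgroup itself above any line of slope 1/5. Otherwise iterated periodicity would carry the classes of (c) into $\Omega_2$, contradicting (a). We do not use that theorem.

## 6. The first $\tau$-Bockstein differential

The $\tau$-Bockstein spectral sequence of $M$ has $E_1=H$, and $d_r$ has degree $(-1,1,r)$. Write $D=d_1$. Write $\partial$ for the derivation of $H$ induced by $\beta$.

The existence of the following self-map is known [Li]. We include a proof because we need it to commute with $\beta$.

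**Lemma 6.1.** *There is $v\in\mathrm{Ext}^{8,4,4}(\operatorname{End}M)$ that reduces modulo $\tau$ to multiplication by $q_1^4$ and commutes with $\beta$.*

*Proof.* We first show that $H^{s,f,w}=0$ when $s\le8$, $f\ge4$ and $w>f$. The group $H$ is a subquotient of $\mathrm{Ext}_B(\mathbb F_2)\otimes Q$. A term involving $q_n$ with $n\ge2$ has $s\ge f+5\ge9$. Any other term is $q_1^c$ times a class of classical degree $(\sigma,k)$, with $\sigma=w-f>0$. Then $1\le k\le\sigma$, so $s=2c+2\sigma+k\ge2f+1\ge9$.

Now $\mathrm{Ext}(\operatorname{End}M/\tau)=H\oplus H\beta$, with $[\beta,a]=\partial a$. So $q_1^2$ is central, and $d_1(q_1^4)=0$ by the Leibniz rule. For $r\ge2$, the target of $d_r(q_1^4)$ vanishes by the first paragraph. So $q_1^4$ lifts to a class $v$. The commutator $[v,\beta]$ lies in $\tau\,\mathrm{Ext}^{7,4,5}(\operatorname{End}M)$, which vanishes for the same reason. ∎

Thus $D$ and $\partial$ extend to $R$. Identify $\Pi$ with a subring of $R$ by $x_n=q_1y_{n+1}$, so that $R=\Pi[h,q_1^{\pm1}]$. The next formula for $D$ is the one that Panchev [Pan] conjectured for the first differential in Palmieri's spectral sequence.

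**Proposition 6.2.** *For $a\in\Pi[h]$ and $j\in\mathbb Z$,*
$$\partial(q_1^ja)=jhq_1^{j-1}a,\qquad D(q_1^ja)=\binom j2h^3q_1^{j-2}a+hq_1^{j-4}\delta a .$$

*Proof.* The map $H\to\mathbb F_2[h,q_1,q_2,\dots]\subset L$ is restriction to
$$A/(\xi_1^2,\xi_2,\xi_3,\dots)=A(1)\otimes\Lambda(\tau_2,\tau_3,\dots).$$
Over this quotient, $D$ and $\partial$ are linear over $h,q_2,q_3,\dots$. So it suffices to find them on $\mathrm{Ext}_{A(1)}(M/\tau)=\mathbb F_2[h,q_1]$.

The relation $h_0h=0$ gives $\partial q_1=h$. For degree reasons $Dq_1=0$. The relation $\tau h^3=0$ in $\mathrm{Ext}_{A(1)}(S)$ gives a class in $\mathrm{Ext}^{4,2,2}_{A(1)}(S/\tau)$ with Bockstein $h^3$. Its image in $\mathbb F_2[h,q_1]$ is therefore nonzero, so it equals $q_1^2$. The Leibniz rule for the action of this class gives
$$\partial q_1^j=jhq_1^{j-1},\qquad Dq_1^j=\binom j2h^3q_1^{j-2}.$$

Hence, on $q_1^{-1}L$, the operators $\partial$ and $h^{-1}D$ are the coefficients of $t$ and $t^2$ in the substitution $q_1\mapsto q_1+ht$ that fixes $h,q_2,q_3,\dots$. This substitution fixes $x_1=hq_2$.

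Put $\epsilon=ht/q_1$, $\mathbf u=\sum u_nF^n$ and $\bar{\mathbf u}=\mathbf u^{-1}$. The substitution sends $\mathbf u$ to $(1+\epsilon)^{-1}(\mathbf u+\epsilon)$. Modulo $\epsilon^3$, it therefore sends $\bar{\mathbf u}$ to
$$(\mathbf u+\epsilon)^{-1}(1+\epsilon)\equiv\big((1+\epsilon+\epsilon^2)\bar{\mathbf u}+\epsilon^2\bar u_1F\bar{\mathbf u}\big)(1+\epsilon).$$
For $n\ge2$, the last factor does not affect the coefficient of $F^n$ modulo $\epsilon^3$. So $x_n=hq_1\bar u_n$ is sent to
$$x_n+\epsilon^2hq_1\bar u_1\bar u_{n-1}^2=x_n+t^2q_1^{-4}x_1x_{n-1}^2 \pmod{t^3}.$$
The formulas follow, since $R$ embeds in $q_1^{-1}L$. ∎

By (F1), $h_0$ acts as zero on $h^{-1}\mathrm{Ext}$ and $\tau$ acts as zero on $h^{-1}\mathrm{Ext}(M)$. So $h^{-1}\mathrm{Ext}$ embeds in $L$ with image $\ker\partial\cap\ker D=\mathbb F_2[h^{\pm1},q_1^4,q_2,\dots]$. This recovers [GI2] and fixes the identification used in Theorem 4.

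Choose a homogeneous basis $\{z\}$ of a complement of $\mathcal B$ in $\ker\delta$. Choose a homogeneous basis $\{a\}$ of a complement of $\ker\delta$ in $\Pi$. Put
$$g_{a,j}=q_1^j\delta a+\binom j2h^2q_1^{j+2}a.$$
By Proposition 6.2, $(R,D)$ is the direct sum of the following two-term complexes of free $\mathbb F_2[h,q_1^{\pm4}]$-modules:
$$q_1^{j+2}z\mapsto h^3q_1^jz\quad(j=0,1),\qquad q_1^{j+4}a\mapsto hg_{a,j}\quad(0\le j\le3).\tag{3}$$

## 7. Proof of Theorem 3

We must rule out higher differentials. We do this by mapping to two simpler objects: $Y$, and a comodule that acts as the cofiber of $x_1$.

### An auxiliary comodule

Let $J\subset A$ be the Brown–Gitler comodule with basis $j_0=1$, $j_4=\bar\xi_1^2$, $j_6=\bar\xi_2$, $j_7=\bar\tau_2$. Its reduced coaction is
$$j_4\mapsto\bar\xi_1^2\otimes j_0,\qquad j_6\mapsto\bar\xi_1\otimes j_4+\bar\xi_2\otimes j_0,\qquad j_7\mapsto\bar\tau_0\otimes j_6+\bar\tau_1\otimes j_4+\bar\tau_2\otimes j_0.$$
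For $X=S$ or $J$, put
$$K_X=v^{-1}\mathrm{Ext}(M\otimes X),\qquad W_X=v^{-1}\mathrm{Ext}(Y\otimes X),\qquad R_X=q_1^{-1}\mathrm{Ext}(M\otimes X/\tau).$$

Over $\Gamma$, the subcomodule $\langle j_4,j_7\rangle$ is the cofiber of $q_1$, and the quotient is the cofiber of $y_2$. By Lemma 4.1(a), the bottom cell $S\to J$ induces the quotient map
$$R\to R_J=R/x_1.$$

Let $V=A/(\tau_0,\xi_1,\xi_2^2,\xi_3^2,\dots)$. As a coalgebra it is exterior on the primitives $\tau_n$ ($n\ge1$) and $\xi_n$ ($n\ge2$). Hence
$$\mathrm{Ext}_V(S)=\mathbb F_2[\tau,q_1,q_2,\dots,b_2,b_3,\dots],\qquad q_n=[\tau_n],\quad b_n=[\xi_n].$$
Over $V$, the comodule $J$ is an extension of trivial comodules. Its connecting map is $j_6\mapsto b_2j_0$ and $j_7\mapsto q_1j_4+q_2j_0$. So the bottom cell gives
$$q_1^{-1}\mathrm{Ext}_V(J)=q_1^{-1}\mathrm{Ext}_V(S)/b_2.\tag{4}$$

Over $V$ the comodule $Y$ is trivial. Restriction followed by projection to the bottom cell of $Y$ gives a map, natural in $X$,
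$$\rho:\mathrm{Ext}(Y\otimes X)\to q_1^{-1}\mathrm{Ext}_V(X).$$

**Lemma 7.1.** *Let $X=S$ or $J$. For $\ell$ sufficiently large, $\rho$ is injective and $\mathrm{Ext}(Y\otimes X)=W_X$. The module $W_X$ is finitely generated and free over $\mathbb F_2[\tau]$ in each bidegree $(s,f)$, with $W_X/\tau=R_X/h$. The map $W_S\to W_J$ is onto.*

*Proof.* By Lemma 4.2 and the five lemma, $q_1$ is bijective on $\mathrm{Ext}(Y\otimes X/\tau)$ for large $\ell$. By Lemma 4.1(a) and change of rings, this group is then $q_1^{-1}\mathrm{Ext}_{\Gamma/\xi_1}(X/\tau)$.

The Hopf algebra $\Gamma/\xi_1$ is a quotient of $V$. So $\rho(x)=0$ implies $x=\tau x'$. The target of $\rho$ has no $\tau$-torsion, so $\rho(x')=0$ as well. Thus $x$ is infinitely $\tau$-divisible, and $x=0$.

It follows that, for large $\ell$, $\mathrm{Ext}(Y\otimes X)$ is $\tau$-torsion-free with reduction $R_X/h$. The remaining claims follow from Nakayama's lemma and $\ell(v)>0$. ∎

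In particular, $\mathrm{Ext}(Y)$ is nonzero in the degree of $\tau^aq_1^cy_2^k$ for all $a,k\ge0$ and all $c$ above a fixed bound. So $\mathrm{Ext}(C)$ is nonzero nearby, and $h$ fails to be bijective nearby. The degrees $(0,0,-1)$, $(2,1,1)$ and $(5,1,3)$ span the cone in Theorem 1. This completes the proof of that theorem.

### Two Bocksteins vanish

The comodule $Y$ has self-maps $\theta_0=\beta\otimes1$ and $\theta_1=ip$.

**Proposition 7.2.** *Both $\theta_0$ and $\theta_1$ act as zero on $W_J$.*

*Proof.* By Lemma 7.1 and (4), it suffices to show that $\rho(\theta_0x)$ and $\rho(\theta_1x)$ are divisible by $b_2$ for every homogeneous $x\in\mathrm{Ext}(Y)$. We may set $\tau=1$. Then $A=\mathbb F_2[t_1,t_2,\dots]$ with $\tau_n=t_{n+1}$ and $\xi_n=t_n^2$, and $Y=\langle1,t_1,t_1^2,t_1^3\rangle$.

Up to reversing the multiplication, $G=\operatorname{Spec}A$ is the group of series $g=1+\sum g_nF^n$. The normal subgroup $\operatorname{Spec}V$ consists of the series $1+a$ with $a=\sum_{n\ge2}a_nF^n$ and $F^2a=0$. Conjugation by $g$ acts by
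$$a\mapsto(a+g_1Fa)g^{-1},\qquad Fa\mapsto(Fa)g^{-1}.$$
The cohomology of $V$ is the symmetric algebra on its primitives, which are spanned by the coefficients of $a$ and $Fa$. So it is the ring of polynomial functions of the pair
$$\mathbf q=\sum_{n\ge1}q_nF^{n+1},\qquad\mathbf b=\sum_{n\ge2}b_nF^{n+1},$$
and $G$ acts by the same linear formulas.

The restriction of $x$ to $V$ is a $G$-invariant element $\sum_{i=0}^3\varphi_i\otimes t_1^i$ of $\mathrm{Ext}_V(\mathbb F_2)\otimes Y$. Here $\varphi_1=\rho(\theta_0x)$ and $\varphi_2=\rho(\theta_1x)$. Since $g$ acts on $Y$ by $t_1\mapsto t_1+g_1$, invariance gives
$$\varphi_0\big((\mathbf q+g_1\mathbf b)g^{-1},\,\mathbf bg^{-1}\big)=\sum_{i=0}^3\varphi_i(\mathbf q,\mathbf b)\,g_1^i.\tag{5}$$
This holds for points with values in any commutative $\mathbb F_2$-algebra.

Take a point $(\mathbf q,\mathbf b)$ over $k=\overline{\mathbb F}_2$ with $q_1\ne0$ and $b_2=0$. We construct an element $g$ over $k[t^{1/4}]/(t^4)$ that fixes this point and has $g_1=t$.

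Write $\mathbf q=\mathbf q'F^2$, where $\mathbf q'$ is invertible. Since $b_2=0$, the series $\mathbf b$ is a left multiple of $F^4$. Hence
$$\mathbf q'^{-1}\,t\,\mathbf b=\sum_{j\ge4}c_jF^j\qquad\text{with }c_j\in t\,k[t]/(t^4).$$
Each $c_j$ has a fourth root in $k[t^{1/4}]/(t^4)$. Put
$$g=1+tF+\sum_{j\ge4}c_j^{1/4}F^{j-2}.$$
Then $F^2(g-1)=\sum c_jF^j$, so $\mathbf qg=\mathbf q+t\mathbf b$. Also $F^4(g-1)=\sum c_j^4F^{j+2}=0$, so $\mathbf bg=\mathbf b$.

For this $g$, the left side of (5) is $\varphi_0(\mathbf q,\mathbf b)$. Since $t,t^2,t^3$ are linearly independent, $\varphi_1$ and $\varphi_2$ vanish at the point. Such points are dense in the hyperplane $b_2=0$. So $b_2$ divides $\varphi_1$ and $\varphi_2$. ∎

### Collapse

Consider the $\tau$-Bockstein spectral sequence of $K_X$, with $E_1=R_X$. Recall that the boundaries of $d_1,\dots,d_r$ together are the reductions of the elements of $K_X$ killed by $\tau^r$.

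**Lemma 7.3.** *For $X=J$, we have $d_r=0$ for all $r\ge2$.*

*Proof.* Put $\Pi'=\mathbb F_2[q_1^{\pm4},x_2,x_3,\dots]$. Since $\delta\equiv0$ modulo $x_1$, Proposition 6.2 gives
$$E_2=\Pi'\{1,q_1\}\otimes\mathbb F_2[h]/h^3,$$
and all $D$-boundaries lie in $h^3R_J$.

By Proposition 7.2, $ip=0$ and $\beta p=p\theta_0=0$. So both $i$ and $\beta$ vanish on $\ker h=\operatorname{im}p\subset K_J$.

Suppose $a\in K_J$ and $\tau^ra=0$. Since $W_J$ has no $\tau$-torsion, $i(a)=0$, so $a=ha'$. Then $\tau^ra'\in\ker h$, so $\tau^ri(a')=0$ and $\tau^r\beta a'=0$. Using again that $W_J$ has no $\tau$-torsion, we obtain
$$a=ha',\qquad a'\in hK_J,\qquad \tau^r\beta a'=0.\tag{6}$$

Suppose $r\ge2$ is least with $d_r\ne0$. By (6), $\operatorname{im}d_r\subset h^2E_2$. Since $d_r$ is $h$-linear, it vanishes on $hE_2$.

Grade by $2s+f$ modulo 4. Then $\Pi'$ has degree 0, $q_1$ has degree 1, $h$ has degree 3, and $d_r$ has degree $-1$. The possible sources $\Pi'\{1,q_1\}$ have degrees 0 and 1. The possible targets $h^2\Pi'\{1,q_1\}$ have degrees 2 and 3. Therefore
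$$\operatorname{im}d_r\subset h^2q_1\Pi'.\tag{7}$$

Choose $a$ killed by $\tau^r$ whose reduction is $h^2q_1\pi$ modulo $h^3$, with $0\ne\pi\in\Pi'$. The reduction of $a'$ is $hq_1\pi$ modulo $h^2$. By Proposition 6.2, the reduction of $\beta a'$ is $h^2\pi$ modulo $h^3$. By (6), $h^2\pi\in\operatorname{im}d_r$. This contradicts (7). ∎

**Lemma 7.4.** *For $X=S$, we have $d_r=0$ for all $r\ge2$.*

*Proof.* By Lemmas 7.1 and 7.3, the image of a first nonzero higher differential lies in the kernel of
$$E_2(M)\to R/h\ \oplus\ E_2(M\otimes J).$$

By (3), $E_2(M)$ has an $\mathbb F_2[q_1^{\pm4}]$-basis consisting of the $g_{a,j}$ and the $h^iq_1^jz$ with $0\le i\le2$ and $0\le j\le1$. The $g_{a,j}$ and $q_1^jz$ remain independent in $R/h$. So the kernel is spanned by the classes $h^iq_1^j\zeta$, where $i\in\{1,2\}$, $j\equiv0,1\pmod4$, and $\zeta\in(\ker\delta\cap x_1\Pi)/\mathcal B$.

Write $\delta=x_1\delta'$. Over $\mathbb F_2[x_1^2,x_2^2,\dots]$, the complex $(\Pi,\delta')$ is $\langle1,x_1\rangle$ tensored with the Koszul complex of the regular sequence $x_1^2,x_2^2,\dots$. Its homology is $\langle1,x_1\rangle$. Hence
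$$(\ker\delta\cap x_1\Pi)/\mathcal B=x_1\ker\delta'/x_1\operatorname{im}\delta'=\langle x_1,x_1^2\rangle.$$

The degree $2w-s$ is 0 on $q_1$ and is 1 on $h$ and on each $x_n$. So it is nonnegative on $R$, and at most 4 on the kernel above. But $d_r$ raises it by $2r+1\ge5$. ∎

### The module structure

Write $K=K_S$. The kernel of $h$ on $K$ is a quotient of $W_S$, so it is bounded above in weight in each bidegree $(s,f)$. The same then holds for $\ker h^3$, which contains $\tau K$ by (F1). So $K$ has no nonzero infinitely $\tau$-divisible element.

Lemma 7.4 now implies that every $D$-cycle lifts to $K$, and that $\tau K\cap\ker\tau=0$. Thus reduction modulo $\tau$ gives
$$K/\tau\cong\ker D,\qquad \ker(\tau:K\to K)\cong\operatorname{im}D.\tag{8}$$

For $j=0,1$, lift $q_1^jz$ to $K$. The lift is killed by $\tau h^3$.

For $0\le j\le3$, lift the boundary $hg_{a,j}$ to a class killed by $\tau$. This class maps to zero in $W_S$, so it equals $h\tilde g_{a,j}$ for some $\tilde g_{a,j}$. Then $\tilde g_{a,j}$ lifts $g_{a,j}$ and is killed by $\tau h$.

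These lifts define a map $\Phi\to K$, where $\Phi$ is the module displayed in Theorem 3. By (3) and (8), it is bijective modulo $\tau$ and on the kernels of $\tau$. The induced map $\Phi/\ker\tau\to K/\ker\tau$ is therefore bijective modulo $\tau$. Both of these modules are $\tau$-torsion-free and bounded above in weight in each bidegree. By Nakayama's lemma the induced map is bijective, and hence so is $\Phi\to K$. This proves Theorem 3. ∎

## 8. Proof of Theorem 4

We work in $\Omega_\kappa$, increasing $\kappa$ finitely many times to absorb bounded shifts of degree.

**(a)** By Proposition 5.1 and Lemma 4.2, $H\to R$ is injective and $H/h\to R/h$ is bijective. So $h$ acts bijectively on $R/H$. By Proposition 6.2, $Dq_1^2+q_1^2D=h^3$. Hence $R/H$ is $D$-acyclic.

The localized and unlocalized $\tau$-Bockstein spectral sequences therefore have the same $E_2$-page in this region. By Lemma 7.4 and induction on $r$, no $d_r$ with $r\ge2$ has a nonzero target in the region.

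Consequently every $D$-cycle of $H$ lifts to $\mathrm{Ext}(M)$. Also $\tau\mathrm{Ext}(M)$ is $\tau$-torsion-free, and its reduction modulo $\tau$ is a shift of $E_2$. So $\tau\mathrm{Ext}(M)\to\tau K$ is bijective. These two submodules are exactly the $h$-power torsion, by (F1) and because $H$ and $R$ have no $h$-power torsion here.

**(b)** Such a class maps to a $\tau$-power torsion element of $\tau\mathrm{Ext}(M)$, which is zero. So the class is divisible by $h_0$, and it is killed by $h$.

**(c)** By Lemma 4.1(b), $x=h^kq_1^c\varphi$ lies in $R$ exactly when $k\ge\lambda(\varphi)$. This is necessary for $x$ to come from $\mathrm{Ext}$.

Suppose $k>\lambda(\varphi)$. Then $q_1h^{-1}x$ lies in $R\cap L$, so it lies in $H$ by Lemma 4.3. As a polynomial in the $q_n$, all its $q_1$-exponents are $1$ modulo 4, so it is a $D$-cycle. By the proof of (a), it lifts to $\mathrm{Ext}(M)$. Project this lift to the top cell of $M$. We get a class of $\mathrm{Ext}$ whose image in $L$ is $\partial(q_1h^{-1}x)=x$. ∎
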